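# Phase separation and meta-stability of the ABC model at arbitrary densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ABC model on a ring separates into three pure domains for every fixed asymmetry and all positive densities, as predicted by Evans, Kafri, Koduvely and Mukamel. For unequal densities the dynamics is not reversible and its stationary state is not explicit. We identify this state up to an exponentially small error in total variation. We also show that, on an exponential time scale, the three domains move together as a Brownian motion.

## 1. Introduction

The ABC model is an exchange dynamics for three species of particles. Each site of a ring with $N$ sites carries one of the letters $A,B,C$. Fix $0<q<1$. Neighboring letters are exchanged according to
$$AB\to BA,\qquad BC\to CB,\qquad CA\to AC$$
at rate $q$, and the reverse exchanges occur at rate $1$. The numbers $N_A,N_B,N_C$ of letters of each species are conserved.

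Evans, Kafri, Koduvely and Mukamel [7, 8] introduced the model as an example of phase separation in one dimension under a local, irreducible dynamics. When $N_A=N_B=N_C$ the process is reversible with respect to an explicit Gibbs measure, from which they deduced that the letters form three pure domains. They predicted the same behavior for all positive densities. To our knowledge this prediction has remained open.

Earlier rigorous work uses either a Gibbs measure or a small parameter. The model on an interval is reversible at all densities [2], and the weakly asymmetric dynamics at equal densities is studied in [4]. The closest result is due to Misturini [12]. He proved segregation and Brownian motion of the domains for unequal numbers, but in the limit $q\downarrow0$, with the size of the ring restricted in terms of $q$. At fixed $q$ it is not enough to show that three domains are stable, because another phase could live longer. Indeed, in the weakly asymmetric limit the homogeneous profile is linearly stable when one species dominates [5].

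In this article we prove the prediction for every fixed $q$ and all positive densities, and we describe the motion of the domains.

We follow the approach to meta-stability of Beltrán and Landim [3], also used in [12]. One chooses a reference configuration in each well, bounds the time needed to enter the set of these configurations, and studies the trace of the process, whose jump rates are expressed by capacities. Here the trace on the perfectly segregated configurations is translation invariant, so its stationary state is known. The stationary state of the full process is then determined by the excursions, which we control by two estimates.

(a) From any configuration, the mean time to reach a segregated configuration is at most $\exp(N\log^4N)$.

(b) An excursion lasts longer than $2\exp(N^{0.7})$ with probability at most $\exp(-c_0N\log^5N)$.

The first bound is crude, but the second is strong enough to absorb it. No description of the competing phases is needed.

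## 2. Notation and Results

### 2.1. Phase separation

Fix $0<q<1$ and $\rho>0$, and assume throughout that
$$M:=\min\{N_A,N_B,N_C\}\ge\rho N .$$
Constants $c_0,C_0$ depend only on $q,\rho$ and may change from line to line. All statements are for $N$ large. A quantity is *negligible* if it is $O(N^{-k})$ for every $k$, uniformly in the other parameters.

Set $A^+=B$, $B^+=C$, $C^+=A$, and let $\alpha^-$ be the species which precedes $\alpha$. An exchange $\alpha\alpha^+\to\alpha^+\alpha$ is called *uphill*, and its reverse *downhill*. The rates are invariant under cyclic permutations of the species, and under a reflection of the ring combined with a transposition of two species. Denote the process by $\eta_t$ and its unique invariant probability measure by $\mu_N$.

Let $\omega_0=A^{N_A}B^{N_B}C^{N_C}$, let $\omega_k$ be its translate by $k$, and let $\Sigma=\{\omega_k:k\in\mathbb Z/N\mathbb Z\}$.

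An *interface* between $\alpha$ and $\alpha^+$ is a finite word $w$ in these two letters which is empty, or begins with $\alpha^+$ and ends with $\alpha$. Let $a(w)$ and $b(w)$ be its numbers of letters $\alpha$ and $\alpha^+$. Let $|w|$ be its number of *inversions*, that is, of pairs in which an $\alpha^+$ precedes an $\alpha$. Interfaces correspond to integer partitions: $|w|$ is the size, and $a,b$ are the lengths of the first row and column. Set
$$\nu(w)=Z^{-1}q^{|w|},\qquad Z=\prod_{n\ge1}(1-q^n)^{-1}.$$
To write $w$ at the boundary between two domains means to write it on the last $a(w)$ sites of the left domain and the first $b(w)$ sites of the right one.

Choose $k$ uniformly and write three independent $\nu$-distributed interfaces at the boundaries of $\omega_k$. If they overlap, keep $\omega_k$. Denote by $\pi_N$ the law of the result.

**Theorem 2.1.** *We have*
$$\|\mu_N-\pi_N\|_{\rm TV}\le q^M\exp(N^{3/4}).$$

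In particular $\mu_N(\Sigma)\to Z^{-3}$, and the stationary state has long-range order:
$$\mu_N[\eta(0)=\eta(x)=A]=\frac{N_A}N+O\Big(\frac{1+|x|}N\Big).$$

### 2.2. Meta-stability

The trace of $\eta_t$ on $\Sigma$ is obtained by deleting the time spent outside $\Sigma$. It is a random walk. Denote by $r_N(k)$ the rate at which it jumps from $\omega_0$ to $\omega_k$, $k\neq0$, and set
$$\theta_N^{-1}=\mu_N(\Sigma)\,\{r_N(1)+r_N(-1)\}.$$
Let $X_t$ be the index of the last element of $\Sigma$ visited by time $t$.

**Theorem 2.2.** *We have $c_0q^M\le r_N(1)\le C_0Nq^M$, and*
$$q^{-M}\Big\{|r_N(1)-r_N(-1)|+\sum_{k\ne0,\pm1}r_N(k)\Big\}$$
*is negligible. Starting from $\omega_0$, the process $N^{-1}X_{tN^2\theta_N}$ converges in the Skorohod topology to standard Brownian motion on $\mathbb R/\mathbb Z$. For every $t$, with probability tending to one, $\eta_s$ and $\omega_{X_s}$ differ at no more than $N^{2/3}$ sites for all $s\le tN^2\theta_N$.*

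### 2.3. Entry times

Denote by $H_F$ the entry time in a set $F$, and by $T$ the first return time to $\Sigma$ after the first jump. Set $t_0=\exp(N^{0.7})$ and $t_1=2t_0$.

**Proposition 2.3.** $\max_\eta\mathbb E_\eta[H_\Sigma]\le\exp(N\log^4N)$.

**Proposition 2.4.** *Start from $\omega_0$. With probability at least $1-\exp(-c_0N\log^5N)$, we have $T\le t_1$, and $\eta_s$ differs from $\omega_0$ at no more than $N^{2/3}$ sites for all $s\le t_1$.*

These propositions and Theorem 2.1 are proved in Section 3, and Theorem 2.2 in Section 4. General facts on Markov processes are collected in Section 5.

## 3. Phase separation

Throughout, $\ell=8\lceil\log^{3/2}N\rceil$, so that $q^{c_0\ell}$ is negligible.

### 3.1. Interfaces

A *decomposition* of $\eta$ is a way of writing it cyclically as $p_1w_1\cdots p_nw_n$. Here $p_j$ is a non-empty block of letters $\alpha_j$, $\alpha_{j+1}=\alpha_j^+$, and $w_j$ is an interface between $\alpha_j$ and $\alpha_{j+1}$. Sorting every $w_j$ produces $n$ pure *domains*, with lengths $l_1,\dots,l_n$. The length of $p_j$ is
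$$l_j-b(w_{j-1})-a(w_j),$$
which we call the *margin* of domain $j$.

Let each $w_j$ evolve independently, as the word $\cdots\alpha_j\alpha_jw_j\alpha_{j+1}\alpha_{j+1}\cdots$ on its own copy of $\mathbb Z$. Up to the *contact time* $\tau$, the first time a margin vanishes, this realizes the ABC process.

Each interface is an asymmetric exclusion process, reversible with respect to the blocking measure $\nu$ [11]. On a closed segment of $k$ sites this process has spectral gap $1+q-2\sqrt q\cos(\pi/k)$ [9, 10]. Letting the segment grow, we see that the interface process, and any product of copies of it, has gap at least $\gamma=(1-\sqrt q)^2$. Removing the first row or column of a partition shows that
$$\nu(a=k)=\nu(b=k)\le q^k. \tag{3.1}$$

**Lemma 3.1.** *Start the independent interfaces from a decomposition.*

*(a) If a margin is initially at least $\ell/2$, the probability that it vanishes before time $N^3$ is negligible.*

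*(b) The law at time $N^3$ is at negligible total variation distance from $\nu^{\otimes n}$. If $n=3$, then outside a negligible event all interfaces are simultaneously empty at some time before $N^3$.*

*(c) If instead the initial law is $\nu^{\otimes n}$, then $\mathbb P[\tau\le t]\le C_0N^2(1+t)q^{\min_jl_j}$, where $\tau=0$ if some margin is initially non-positive.*

*Proof.* Only one exchange decreases $a$, and only one decreases $b$. Hence (c) follows from (3.1) and Lemma 5.2(c).

For (a), regard the letters $\alpha^+$ as particles. Take a $\nu$-distributed interface $\bar w$ and shift it by $a(w(0))$ sites to the left. Each of its particles lies weakly to the left of the corresponding particle of $w(0)$. The basic coupling [11] preserves this order, so $a(w(t))\le a(w(0))+a(\bar w(t))$. As in (c), outside a negligible event $a(\bar w(t))<\ell/4$ for all $t\le N^3$. The same argument applies to $b$.

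Part (b) follows from Lemma 5.2(a),(b), since $|w_j(0)|\le N^2$. $\square$

### 3.2. Proof of Proposition 2.3

We steer the process along the coarsening mechanism described in [8], in which particles leak through the shortest domain.

A decomposition is *calm* if $l_j\ge\ell$ and $a(w_j),b(w_j)\le\ell/8$ for all $j$. An operation has *cost* $\kappa$ if the process performs it within time $e^{C_0N}$ with probability at least $e^{-\kappa}$. Two operations are immediate.

- *Forcing.* A prescribed sequence of $k\le N^2$ exchanges has cost $C_0k\log N$, by Lemma 5.1(c).
- *Relaxation.* If all lengths are at least $\ell$ and all margins at least $\ell/2$, reaching a calm decomposition with the same domains has cost $1$, by Lemma 3.1 and (3.1).

**Lemma 3.2.** *Each of the following operations leads to a calm decomposition.*

*(a) From any configuration, some calm decomposition is reached at cost $C_0N\ell\log N$.*

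*(b) Suppose the decomposition is calm, $n\ge6$, $l_i=\min_jl_j$ and $l_{i+1}>\ell$. Transferring one particle from domain $i+1$ to domain $i-2$ has cost $C_0\ell\log N$. The mirror statement also holds.*

*(c) Suppose the decomposition is calm, $n\ge6$ and $l_i=l_{i+1}=\ell$. Replacing the six lengths $l_{i-2},\dots,l_{i+3}$ by*
$$l_{i-2}+l_{i+1},\qquad l_{i-1}+l_{i+2},\qquad l_i+l_{i+3} \tag{3.2}$$
*has cost $C_0\ell^2\log N$.*

*Proof.* (a) Read the ring from left to right, and close an arc as soon as it contains at least $4\ell$ letters of each species. A remainder, possibly empty, is left. Move $2\ell$ letters of each species to the right end of the last closed arc, and attach them to the remainder. Every arc now has at least $2\ell$ letters of each species, and at most $6\ell$ letters of some species $\alpha^-$.

By moving at most $10\ell$ letters inside an arc, we give it the form $A^\ell B^\ell C^\ell A^\ell B^\ell C^\ell$ with two insertions. The surplus letters $\alpha^-$ are added to a block of that species. The remaining word, which contains only $\alpha$ and $\alpha^+$, is left between consecutive blocks of these two species. This takes $C_0N\ell$ exchanges in total, and all margins are then at least $\ell$. Force these exchanges and relax.

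(b) Let $m=l_i$. Let $F$ be the event that $w_{i-1}$ is empty, $w_i=\alpha_{i+1}\alpha_i^{m-\ell/2}$, and $a,b\le\ell/8$ for the other interfaces. Then $\nu^{\otimes n}(F)\ge c_0q^{m-\ell/2}$. By Lemma 3.1(a),(b), after time $N^3$ we may assume that the interfaces are stationary. By Lemma 5.2(a), with probability at least $3/4$ they enter $F$ within a further time $C_0q^{-m+\ell/2}$. By Lemma 3.1(c), a contact during this time has negligible probability.

Once in $F$, force the first letter of $w_i$ to make $\ell$ steps to the left. It crosses the rest of domain $i$ and $\ell/2$ letters of domain $i-1$. Since $\alpha_{i+1}=\alpha_{i-2}$, it can now be regarded as the last letter of $w_{i-2}$. The new decomposition has the required lengths, and its margins are at least $\ell/2$. Relax.

(c) The domains $i$ and $i+1$, together with $\ell/2$ sites on each side, contain $\ell$ letters of each species. Rearrange them into $\alpha_{i+1}^\ell\alpha_{i-1}^\ell\alpha_i^\ell$ by forcing at most $9\ell^2$ exchanges. Regard the first block as the end of the interface following domain $i-2$, and the last block as the beginning of the interface preceding domain $i+3$. This decomposition has lengths (3.2) and margins at least $\ell/2$. Relax. $\square$

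*Proof of Proposition 2.3.* Apply Lemma 3.2(a). As long as $n\ge6$, perform the following round. Choose a shortest domain $i$, and assume by symmetry that $l_{i+1}\le l_{i-1}$. Set $m=l_i$ and $d=l_{i+1}$.

By (b) or its mirror, remove a particle from the longer of the domains $i,i+1$ through the shorter one, and repeat until both have length $\ell$. The other domains only grow, so the hypothesis of (b) remains valid. Then apply (c). The round uses at most $2d$ transfers, and its net effect on the original lengths is (3.2).

To count the transfers, consider
$$\Phi_1=\sum_j\min(l_j,l_{j+1})\le N,\qquad \Phi_2=\sum_jl_j\log_2l_j\le N\log_2N .$$
In one round,
$$\Delta\Phi_1+2m\ge\min(l_{i-2}+l_{i+1},\,l_{i-1}+l_{i+2})-\min(l_{i-2},l_{i-1})-\min(l_{i+1},l_{i+2}).$$
The right side is non-negative, and it is at least $d-l_{i-2}-l_{i+2}$. Merging two lengths increases $\Phi_2$ by at least the smaller one, so
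$$\Delta\Phi_2\ge\min(l_{i-2},d)+\min(l_{i+2},d).$$
Therefore $d\le\Delta\Phi_1+\Delta\Phi_2+2m$. Since $m\le N/n$ and $n$ decreases by $3$ in each round, there are at most $C_0N\log N$ transfers. There are at most $N/\ell$ rounds.

When $n=3$, force at most $\ell^2$ exchanges to enter $\Sigma$. The total cost is $C_0N\ell\log^2N=o(N\log^4N)$, and the total time is at most $e^{C_0N}$. These bounds are uniform in the initial configuration, so the Markov property concludes the proof. $\square$

### 3.3. Proof of Proposition 2.4

Start from $\omega_0$. Let $J_\alpha(x)$ be the net number of letters $\alpha$ which have crossed the bond $x=\{x,x+1\}$ to the right. We work with the *lifted* process $\xi=(\eta,J)$.

For a word on an interval, let $I$ be its total number of inversions, summed over the three pairs $(\alpha,\alpha^+)$. An uphill exchange increases $I$ by one, so the dynamics on a closed interval is reversible with respect to $q^I$, as in [2]. Let $I_x(\eta)$ be the value of $I$ when the ring is cut at the bond $x$. The number $V$ of uphill exchanges minus the number of downhill exchanges satisfies, for every $x$,
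$$V=I_x(\eta)-I_x(\omega_0)+\sum_\alpha(N_{\alpha^+}-N_{\alpha^-})J_\alpha(x). \tag{3.3}$$
Indeed, an uphill exchange of $\alpha\alpha^+$ at the bond $x$ itself changes $I_x$ by $1+2N_{\alpha^-}-N_\alpha-N_{\alpha^+}$, and the sum compensates all terms but the first. Thus $V$ is a function of $\xi$, and the lifted process is reversible with respect to the infinite measure $q^V$.

This alone does not confine the process, because $V$ is unbounded below when the densities differ. We must show that energy released in one place is not used to climb in another.

Call the three domains of $\omega_0$ the *sides*. A *defect* is a letter which differs from the letter of $\omega_0$ at its site. The *window* of a side is the set of sites within distance $M/4$ of its center. For a bond $x$ in the side of $\alpha$, at distance $d(x)$ from the center, set
$$u(x)=J_{\alpha^-}(x)-J_{\alpha^+}(x),\qquad g(x)=\big(1-8d(x)/M\big)_+ .$$
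Let $Y_\alpha=\sum_xg(x)u(x)$, the sum being over that side. Set $S=\lceil\log^5N\rceil$. Let $\mathcal N$ be the set of lifted states such that
$$V\le SN,\qquad \max_\alpha Y_\alpha\le SN,\qquad \max_\alpha\max_{x:\,g(x)>0}|J_\alpha(x)|\le\sqrt N . \tag{3.4}$$
Denote by $\zeta$ the exit time from $\mathcal N$.

**Lemma 3.3.** *Every state of $\mathcal N$ has $V\ge-C_0SN$ and at most $C_0\sqrt{SN}$ defects. At most $K=\lceil C_0S\rceil$ of them lie in the windows. Moreover, $|\mathcal N|\le\exp(N^{0.6})$.*

*Proof.* By the bound on $Y_\alpha$, each side has a bond $x_\alpha$ with $g(x_\alpha)>0$ and $u(x_\alpha)\le C_0S$. These bonds cut the ring into three arcs. Call a letter $\alpha^-$ in the arc from $x_\alpha$ to $x_{\alpha^+}$ *foreign*. There are $J_{\alpha^-}(x_\alpha)-J_{\alpha^-}(x_{\alpha^+})$ such letters. The total number of foreign letters is therefore
$$s=u(x_A)+u(x_B)+u(x_C).$$
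Since $s\ge0$, both $s$ and the $|u(x_\alpha)|$ are at most $C_0S$.

Let $W$ be the number of inversions formed by two non-foreign letters of the same arc. Let $n_A$ be the number of $A$'s between $x_A$ and $x_B$. Foreign letters belong to at most $sN$ pairs, so
$$I_{x_A}(\eta)=W+N_B(N_A-n_A)+N_Cn_A+O(sN).$$
The number $n_A$ exceeds its initial value by $J_A(x_A)-J_A(x_B)$. Substituting in (3.3),
$$\begin{aligned}V&=W+(N_B-N_C)J_A(x_B)+(N_C-N_A)J_B(x_A)+(N_A-N_B)J_C(x_A)+O(sN)\\&=W+\sum_\alpha N_\alpha u(x_\alpha)+O(sN).\end{aligned}$$
Hence $V\ge-C_0SN$ and $W\le C_0SN$.

In the arc from $x_A$ to $x_B$, let $d$ be the number of $B$'s in the side of $A$, and $d'$ the number of $A$'s in the side of $B$. Then $dd'\le W$, and $|d-d'|\le s+2\sqrt N$ by (3.4). The other arcs are similar, which bounds the number of defects.

A letter $B$ of this arc which lies in the window of $A$ is consequently followed, within the arc, by at least $M/5$ letters $A$. There are at most $5W/M\le C_0S$ such letters. The other defects in the windows are treated in the same way, or are foreign.

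Finally, $J$ is determined by $\eta$ and by its value at one bond. The bound on $|\mathcal N|$ follows from the bound on the number of defects. $\square$

**Lemma 3.4.** *From any state of $\mathcal N$, $\mathbb P[H_\Sigma\wedge\zeta>t_0]\le e^{-N^2}$.*

*Proof.* Let $h=C_0\sqrt{SN}$ bound the number of defects. We claim that from any state of $\mathcal N$ with $\eta\notin\Sigma$, some path reaches a lower value of $V$ without rising by more than $h$.

This is clear if a downhill exchange is available. Otherwise $\eta$ consists of $n\ge6$ pure domains in cyclic order. A shortest domain $i$ has length at most $h$. If not, two $A$-domains would meet the side of $A$, and a whole $B$-domain between them would consist of defects.

Move the letters of domain $i+1$, one at a time, across domains $i$ and $i-1$. Each letter raises $V$ by $l_i$ and then lowers it by $l_{i-1}\ge l_i$. When domain $i+1$ is exhausted, a downhill exchange is available. This proves the claim.

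Iterating and erasing loops gives a path which enters $\Sigma$ or leaves $\mathcal N$, and rises by at most $h$. Apply Lemma 5.1(b), with length and congestion at most $|\mathcal N|$. The probability in question is at most $\exp\{C_0SN-t_0e^{-3N^{0.6}}\}$. $\square$

Next we bound the distance travelled by defects. A cluster such as $B^mC^m$ may sit for a very long time among the $A$'s, so we cannot bound the total number of exchanges. We count only those made by a leading letter.

Set $R=\lceil N^{3/4}\rceil$. Consider an edge between two states of $\mathcal N$, given by an exchange at a bond $x$ within distance $M/5$ of the center of the side of $A$. The edge is *marked* in either of two cases:

- its upper endpoint has $BA$ at the bond $x$, and no $B$ in $(x,x+R]$;
- its upper endpoint has $AC$ at the bond $x$, and no $C$ in $[x+1-R,x]$.

Marked edges in the other sides are defined by cyclic permutation.

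**Lemma 3.5.** *The probability that $S^5N$ jumps along marked edges occur before $\zeta\wedge t_1$ is at most $e^{-SN}$.*

*Proof.* In the notation of Section 5, we show that for $f$ supported in $\mathcal N$,
$$\sum_{e\text{ marked}}c(e)f(e^+)^2\le C_0K^3D(f)+q^{R/2}\|f\|^2. \tag{3.5}$$
The lemma then follows from Lemmas 5.1(d) and 3.3, because $t_1q^{R/2}\to0$ and $S^5/K^3\ge c_0S^2$.

By symmetry, consider edges of the first kind in the side of $A$. On $[x,x+R]$ the state $\xi=e^+$ reads $BAz$, where $z$ is a word in $A,C$ with $k\le K$ letters $C$. Follow the path
$$BAz\ \longrightarrow\ BzA\ \longrightarrow\ zAB,$$
and call its endpoint $\xi'$. The first part consists of $k$ downhill exchanges. In the second part the $B$ makes $R$ exchanges, of which $k$ are uphill. Thus the descent of the $A$ pays for the climb of the $B$. After $i$ exchanges, $V\le V(\xi)-(i-2K)_+$, and at the end $V(\xi')\le V(\xi)-R+K$.

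Let $e_i$ be the $i$-th edge of the path and $\lambda_i=q^{(i-1-2K)_+/2}$. Then $q^{V(\xi)}\le\lambda_i^2c(e_i)$ and $\sum_i\lambda_i\le C_0K$. By the Cauchy–Schwarz inequality,
$$q^{V(\xi)}f(\xi)^2\le C_0K\sum_i\lambda_i\,c(e_i)(\nabla_{e_i}f)^2+2q^{R-K}q^{V(\xi')}f(\xi')^2 .$$

The oriented edge $e_i$ and the numbers $i,k$ determine $(\xi,x)$. Indeed, if $i\le k$, then $x$ is the position of the last $B$ to the left of the active bond. If $i>k$, the moving $B$ starts this exchange at $x+i-k-1$. In both cases the path can be undone. So, for each $i$, a given edge occurs as $e_i$ at most $C_0K$ times. Also, $\xi'$ and $x$ determine $\xi$. Summing over the marked edges gives (3.5). $\square$

**Lemma 3.6.** $\mathbb P_{\omega_0}[\zeta\le t_1]\le e^{-c_0SN}$.

*Proof.* Set $L=\lceil N^{0.9}\rceil$ and $L'=\lfloor L/(4K+4)\rfloor$. In each side fix consecutive intervals of $L$ sites, all within distance $M/6$ of the center, the first and the last lying on either side of the support of $g$.

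Divide $[0,\zeta\wedge t_1]$ into *epochs*. At the start of an epoch, choose in each interval a bond, called a *cut*, with no defect within distance $L'$. This is possible by Lemma 3.3. The epoch ends when a defect reaches an endpoint of a cut, or at time $\zeta\wedge t_1$. During an epoch no exchange occurs at a cut. The *pieces* between consecutive cuts of a side therefore evolve as independent closed intervals. There are at most $N^{0.1}$ pieces, each of length at most $2L$.

*The number of epochs.* We claim that an epoch which ends before $\zeta\wedge t_1$ contains at least $L'/2$ marked jumps. By symmetry, suppose that a $B$ reaches a cut in the side of $A$. Measure the distance from a $B$ to the cut by the number of $A$'s between them.

If the $B$ comes from the left, the nearest $B$ on that side reduces its distance from $L'$ to $R$. These $L'-R$ jumps are marked.

If it comes from the right, let $d_1\le d_2\le\cdots$ be the distances of the $B$'s of the window which lie to the right of the cut. Set
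$$\Psi=\min\Big\{L',\ \min_i(d_i-Ri)\Big\}.$$
This quantity starts at $L'-RK$ or more, ends below $0$, and changes by unit steps. When it decreases, some $B$, say the $i$-th, has jumped to the left over an $A$ and attains the minimum. The next $B$ of the window, if there is one, then satisfies $d_{i+1}\ge d_i+R$. Also $d_i\le L'+RK$, so the jump occurs within distance $M/5$ of the center. It is therefore marked. Since $RK=o(L')$, the claim follows.

By Lemma 3.5, outside an event of probability $e^{-SN}$ there are at most $2S^5N/L'+1\le N^{0.11}$ epochs. We now examine the three conditions (3.4) at time $\zeta\wedge t_1$.

*The currents.* During an epoch, a current across a bond of a piece changes by at most $K$. Since $KN^{0.11}<\sqrt N$, the third condition holds.

*The sums $Y_\alpha$.* Consider a piece $P$ in the side of $A$. The exchanges $AB\to BA$ and $CA\to AC$ increase both $I$ and $\sum_{x\in P}u(x)$ by one. The exchange $BC\to CB$ increases $I$ by one and decreases that sum by two.

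Let $K_P$ be the number of defects in $P$, and let $U_P$ be the positive part of the change of $I$ on $P$ during the epoch. The net number of exchanges $BC\to CB$ is at most $K_P^2$ in absolute value. Hence
$$\sum_{x\in P}\Delta u(x)\le U_P+3K_P^2,\qquad \sum_{x\in P}|\Delta u(x)|\le2LK_P .$$
Since $0\le g\le1$ and $g$ varies by at most $C_0L/N$ on a piece,
$$\Delta Y_\alpha\le\sum_PU_P+3K^2+C_0KL^2/N .$$
Let $U$ be the sum of all the $U_P$ over the first $\lfloor N^{0.11}\rfloor$ epochs. When there are no further epochs, we obtain $Y_\alpha\le U+o(N)$.

Given the past, each $U_P$ is bounded by the maximal increase $\bar U_P$ of $I$ for the closed dynamics on $P$ during a time $t_1$, and the $\bar U_P$ of one epoch are independent. A piece has at most $N^K$ states, so Lemma 5.1(a) gives
$$\mathbb P[\bar U_P\ge h]\le3(Nt_1+2)N^Kq^h .$$
Thus $\mathbb E[q^{-\bar U_P/2}]\le\exp(2N^{0.7})$, and by successive conditioning $\mathbb E[q^{-U/2}]\le\exp(2N^{0.91})$. It follows that $\mathbb P[U>SN/2]\le e^{-c_0SN}$. Outside this event the second condition holds.

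*The energy.* At most $N|\mathcal N|$ states are adjacent to $\mathcal N$. By Lemma 5.1(a), the probability of reaching one with $V>SN$ by time $t_1$ is at most $3(Nt_1+2)N|\mathcal N|q^{SN}$.

Outside an event of probability $e^{-c_0SN}$, all three conditions thus hold at time $\zeta\wedge t_1$, which means that $\zeta>t_1$. $\square$

*Proof of Proposition 2.4.* The first jump occurs before $t_0$, except with probability $e^{-3qt_0}$. Apply Lemma 3.4 after this jump, together with Lemmas 3.6 and 3.3. $\square$

### 3.4. Proof of Theorem 2.1

Let $\mathbf w_t$ be three independent interfaces, initially empty, coupled with the ABC process up to the contact time $\tau$. Let $T'$ be their first return time to the empty triple $\varnothing$, and let $|\mathbf w|$ be the total size.

Suppose that all margins of $\mathbf w'$ are positive, and that $\mathbf w$ is a neighbor with a vanishing margin. The holding rate at $\varnothing$ is $3q$, so reversing paths gives
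$$3q\,\mathbb P\big[\tau<T',\ \mathbf w_{\tau-}=\mathbf w',\ \mathbf w_\tau=\mathbf w\big]=q^{|\mathbf w|}\,\mathbb P_{\mathbf w'}[H_\varnothing<\tau]. \tag{3.6}$$
Each $\mathbf w$ has at most two such predecessors. If the margin of $\alpha$ vanishes, $\mathbf w$ contains a row and a column, in different partitions, of total length $N_\alpha$. Remove them and sum over the remaining partitions. This gives
$$\mathbb P[\tau<T']\le C_0Nq^M,\qquad \mathbb P\big[\tau<T',\ |\mathbf w_\tau|>M+\ell\big]\le C_0Nq^{M+\ell/2}. \tag{3.7}$$
For the second bound we used $\sum_wq^{|w|/2}<\infty$.

The invariant measure of the trace on $\Sigma$ is uniform. Starting from it, the cycle formula reads
$$\mu_N(f)=\frac1{\mathbb E[T]}\,\mathbb E\Big[\int_0^Tf(\eta_s)\,ds\Big].$$
The same formula for $\mathbf w_t$ and $T'$ represents $\pi_N(f)$. The two cycles coincide unless $\tau<T'$, and their mean lengths are at least $1/3$. Therefore
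$$\|\mu_N-\pi_N\|_{\rm TV}\le C_0\Big\{t_1\,\mathbb P[\tau<T']+\mathbb E[T;\,T>t_1]+\mathbb E[T';\,T'>t_1]\Big\}.$$
By Lemma 5.2(a), $T'$ has an exponential tail. By Propositions 2.3 and 2.4 and the Markov property at $t_1$,
$$\mathbb E[T;\,T>t_1]\le e^{-c_0N\log^5N}\big(t_1+e^{N\log^4N}\big).$$
Together with (3.7), this proves the theorem. $\square$

The same argument gives
$$\mathbb E[T^2]\le C_0, \tag{3.8}$$
since the Markov property yields $\max_\eta\mathbb E_\eta[H_\Sigma^2]\le2(\max_\eta\mathbb E_\eta[H_\Sigma])^2$.

## 4. Meta-stability

In this section we prove Theorem 2.2. We first determine how an excursion ends after a typical contact.

**Lemma 4.1.** *Consider a contact state $\mathbf w$ of $\omega_0$ with $|\mathbf w|\le M+\ell$. Outside a negligible event, the next element of $\Sigma$ visited is $\omega_0$, $\omega_1$ or $\omega_{-1}$, and in the first case all currents return to zero.*

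*Let $\mathbf w^*$ be the mirror image of $\mathbf w$ about the domain in contact. The probability of ending at $\omega_1$ from $\mathbf w$ and that of ending at $\omega_{-1}$ from $\mathbf w^*$ differ by a negligible amount.*

*Proof.* Say the contact is in the domain of $A$. The two adjacent interfaces penetrate it to depths which add up to $N_A$. By symmetry, assume that the first $B$ has depth at least $N_A/2$. Apart from this $B$ and the last $C$, all defects are within distance $\ell+1$ of a domain boundary.

Place two cuts outside the domain of $A$, at distance $\lfloor M/2\rfloor$ from its ends. Place a third inside it, at distance $\lfloor M/4\rfloor$ from its right end. The defect nearest to a cut on either side approaches it at rate at most $1$. So, outside a negligible event, no defect comes within $M/10$ of a cut before time $\sqrt N$, and the three arcs evolve as closed intervals.

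The arc containing the boundary between $C$ and $A$ holds exactly one $B$. Let $w$ be the interface obtained by deleting it. Within the arc, let $i$ be the number of $A$'s to its left and $j$ the number of $C$'s to its right. Up to a constant, the energy of the arc is
$$V=|w|-i-j,$$
and initially $V\le\ell$. Let $G$ be the set of states of the arc with no defect within $M/10$ of its ends, and with
$$V\le3\ell,\qquad i<b(w)+\ell,\qquad j<a(w)+\ell .$$

Since $j>0$ implies $i\le b(w)$, the last two conditions give $i+j\le a(w)+b(w)+\ell$. Hence $V\ge-\ell-1$ on $G$, and the partition $w$ has at most $V+\ell+1$ boxes outside its first row and column. There are $e^{O(\sqrt n)}$ partitions of size at most $n$. Thus at most $N^3e^{C_0\sqrt\ell}$ states satisfy these two conditions and $V\le3\ell+1$. By Lemma 5.1(a), an exit from $G$ before time $\sqrt N$ which violates only the bound on $V$ has negligible probability.

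Moreover $|w|\ge ij$, so $(i-1)(j-1)\le V+1$ and $\min(i,j)\le C_0\sqrt\ell$ on $G$. Move the $B$ to the left if $i\le j$, and to the right otherwise. This path rises by at most $C_0\sqrt\ell$ and leaves $G$ within $C_0\ell$ steps. Each edge is used by at most $C_0\ell$ such paths. Since $q^{C_0\sqrt\ell}\ell^{-2}=N^{-o(1)}$, Lemma 5.1(b) shows that $G$ is left before time $\sqrt N$, outside a negligible event.

Two exits remain. If $i\ge b(w)+\ell$, then $\ell$ letters $A$ separate the $B$ from the last $C$. The configuration has a decomposition with the domains of $\omega_0$, and the currents at the two outer cuts are zero. If $j\ge a(w)+\ell$, then $\ell$ letters $C$ separate the $B$ from the first $A$. Regarding it as part of the interface between $B$ and $C$, we obtain a decomposition with the domains of $\omega_1$.

In both cases all margins are at least $\ell$. By Lemma 3.1, outside a negligible event the interfaces become empty before the next contact. This proves the first assertion. The second follows because the closed arc used for $\mathbf w^*$ is the mirror image of the one used for $\mathbf w$. $\square$

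*Proof of Theorem 2.2.* The rates of the trace are $r_N(k)=3q\,\mathbb P_{\omega_0}[\eta_T=\omega_k]$, and a jump requires a contact. By (3.7) and Lemma 4.1, $r_N(\pm1)\le C_0Nq^M$, and $q^{-M}\sum_{k\ne0,\pm1}r_N(k)$ is negligible.

Consider the weights (3.6) with $|\mathbf w|\le M+\ell$. The two domains not in contact have margins at least $M/2$. By Lemma 3.1, ignoring contacts in these domains changes $\mathbb P_{\mathbf w'}[H_\varnothing<\tau]$ by a negligible amount. After this change the weights are invariant under reflection. The factors $q^{|\mathbf w|}$ sum to at most $C_0Nq^M$, so Lemma 4.1 shows that $q^{-M}|r_N(1)-r_N(-1)|$ is negligible.

For the lower bound, consider the trace of the lifted process on the states with $\eta\in\Sigma$. By reversibility, its holding rate at the initial state is the capacity between that state and the others [3, Section 5]. To apply this finite-volume identity, add the complement of a large finite set to the target and let the set grow, which is legitimate because $T<\infty$ almost surely.

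Carry one letter around the ring, first uphill through a domain of length $M$ and then downhill through the next one. This path has resistance $\sum_ec(e)^{-1}\le C_0q^{-M}$, so the capacity is at least $c_0q^M$. By (3.7) and Lemma 4.1, it differs from $r_N(1)+r_N(-1)$ by a negligible multiple of $q^M$. Hence $r_N(1)\ge c_0q^M$.

With probability tending to one, the first $O(N^2)$ jumps of the trace can now be coupled with those of a simple symmetric random walk. Successive cycles have independent and identically distributed lengths and holding times, with bounded second moments by (3.8). Thus the time spent in $\Sigma$ up to $tN^2\theta_N$, divided by $\mu_N(\Sigma)N^2\theta_N$, converges to $t$ in probability, locally uniformly. Donsker's theorem and this time change give the Brownian limit.

Finally, the expected number of cycles started before $tN^2\theta_N$ is at most $e^{C_0N}$. The last assertion follows from Proposition 2.4 and a union bound. $\square$

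## 5. Markov processes

We collect here the general estimates used above. The arguments are standard; see [1], and [6] for the method of paths.

### 5.1. Processes in a potential

Consider a countable graph and a function $V$ which differs by one between neighbors. The process jumps along each edge at rate $q$ upwards and at rate $1$ downwards, and its total jump rate is at most $N$. It is reversible with respect to $q^V$. Let $e^+$ and $e^-$ be the upper and lower endpoints of an edge $e$. Set $c(e)=q^{V(e^+)}$, $\nabla_ef=f(e^+)-f(e^-)$, and
$$D(f)=\sum_ec(e)(\nabla_ef)^2,\qquad \|f\|^2=\sum_\xi q^{V(\xi)}f(\xi)^2,\qquad m_\xi(F)=\sum_{\xi'\in F}q^{V(\xi')-V(\xi)}.$$

**Lemma 5.1.** *Start the process from $\xi$, and let $G$ be a finite set containing $\xi$.*

*(a) For every set $F$, $\mathbb P[H_F\le t]\le3(Nt+2)\,m_\xi(F)$.*

*(b) Suppose that each $\xi'\in G$ is joined to $G^c$ by a self-avoiding path of at most $n_1$ edges on which $V\le V(\xi')+h$. Suppose that each edge belongs to at most $n_2$ of these paths. Then*
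$$\mathbb P[H_{G^c}>t]\le m_\xi(G)^{1/2}\exp\{-tq^h/(n_1n_2)\}.$$

*(c) With probability at least $e^{-1}(q/N)^k/k!$, the process follows a prescribed path of $k$ steps during $[0,1/N]$ and makes no other jump.*

*(d) Let $\mathcal M$ be a set of edges of $G$. Suppose that, for some $\Gamma\ge1$, $\varepsilon\ge0$ and all $f$ supported in $G$,*
$$\sum_{e\in\mathcal M}c(e)f(e^+)^2\le\Gamma D(f)+\varepsilon\|f\|^2 .$$
*Then the probability of making $v$ jumps along $\mathcal M$ before $t\wedge H_{G^c}$ is at most*
$$3(Nt+2)\,m_\xi(G)^{1/2}\exp\{\varepsilon(t+1)-v/(8\Gamma)\}.$$

*Proof.* (a) After any stopping time, the process stays put for a time $1/N$ with probability at least $1/3$. Hence $\mathbb P[H_F\le t]\le3\sum_{0\le k\le Nt+1}\mathbb P[\xi_{k/N}\in F]$. By reversibility each term is at most $m_\xi(F)$.

(b) The Cauchy–Schwarz inequality along the paths gives $\|f\|^2\le n_1n_2q^{-h}D(f)$ for $f$ supported in $G$. Apply the semigroup killed outside $G$ to $\mathbf 1_G$, and use $|f(\xi)|\le q^{-V(\xi)/2}\|f\|$.

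(c) Each prescribed jump has rate at least $q$, and the total rate is at most $N$. Integrate over the jump times.

(d) Let $Q_s$ count the jumps along $\mathcal M$ up to time $s$, and let $\vartheta=1/(8\Gamma)$. The function $\xi\mapsto\mathbb E_\xi[e^{\vartheta Q_s};\,s<H_{G^c}]$ is obtained by applying to $\mathbf 1_G$ a symmetric semigroup whose generator has quadratic form
$$-D(f)+2(e^\vartheta-1)\sum_{e\in\mathcal M}c(e)f(e^+)f(e^-).$$
Since $2f(e^+)f(e^-)\le3f(e^+)^2+(\nabla_ef)^2$ and $e^\vartheta-1\le1/(4\Gamma)$, this form is at most $\varepsilon\|f\|^2$. Therefore
$$\mathbb P[Q_s\ge v,\ s<H_{G^c}]\le m_\xi(G)^{1/2}e^{\varepsilon s-\vartheta v}.$$
Sum over the times $k/N$, as in (a). $\square$

### 5.2. Processes with a spectral gap

**Lemma 5.2.** *Consider a Markov process on a countable set which is reversible with respect to a probability measure $\nu$ and has spectral gap at least $\gamma$. Let $\phi(F)$ be the stationary rate of jumps from $F$ to $F^c$. Then:*

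*(a) $\mathbb P_\nu[H_F>t]\le e^{-\gamma\nu(F)t}$.*

*(b) $\|\mathbb P_w[w_t\in\cdot\,]-\nu\|_{\rm TV}\le\nu(w)^{-1/2}e^{-\gamma t}$.*

*(c) $\mathbb P_\nu[H_F\le t]\le\nu(F)+t\,\phi(F)$.*

*Proof.* If $f$ vanishes on $F$, then ${\rm Var}_\nu(f)\ge\nu(F)\,\nu(f^2)$. So the process killed on $F$ has bottom of the spectrum at least $\gamma\nu(F)$, which gives (a). Part (b) is the $L^2$ contraction applied to the initial density. For (c), the mean number of entries in $F$ during $[0,t]$ equals $t\,\phi(F)$, by stationarity. $\square$

## References

[1] D. Aldous, J. Fill. *Reversible Markov Chains and Random Walks on Graphs.* Unfinished monograph, 2002.

[2] A. Ayyer, E. A. Carlen, J. L. Lebowitz, P. K. Mohanty, D. Mukamel, E. R. Speer. Phase diagram of the ABC model on an interval. *J. Stat. Phys.* 137 (2009).

[3] J. Beltrán, C. Landim. Meta-stability and condensed zero-range processes on finite sets. arXiv:0802.2171.

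[4] L. Bertini, N. Cancrini, G. Posta. On the dynamical behavior of the ABC model. *J. Stat. Phys.* 144 (2011).

[5] M. Clincy, B. Derrida, M. R. Evans. Phase transition in the ABC model. *Phys. Rev. E* 67 (2003).

[6] P. Diaconis, D. Stroock. Geometric bounds for eigenvalues of Markov chains. *Ann. Appl. Probab.* 1 (1991).

[7] M. R. Evans, Y. Kafri, H. M. Koduvely, D. Mukamel. Phase separation in one-dimensional driven diffusive systems. *Phys. Rev. Lett.* 80 (1998).

[8] M. R. Evans, Y. Kafri, H. M. Koduvely, D. Mukamel. Phase separation and coarsening in one-dimensional driven diffusive systems: local dynamics leading to long-range Hamiltonians. *Phys. Rev. E* 58 (1998).

[9] T. Koma, B. Nachtergaele. The spectral gap of the ferromagnetic XXZ chain. *Lett. Math. Phys.* 40 (1997).

[10] C. Labbé, H. Lacoin. Cutoff phenomenon for the asymmetric simple exclusion process and the biased card shuffling. *Ann. Probab.* 47 (2019).

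[11] T. M. Liggett. *Interacting Particle Systems.* Springer, 1985.

[12] R. Misturini. Evolution of the ABC model among the segregated configurations in the zero-temperature limit. *Ann. Inst. Henri Poincaré Probab. Stat.* 52 (2016). arXiv:1403.4981.
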